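\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{trm}{Theorem}
\newtheorem{prop}[trm]{Proposition}
\newtheorem{lemma}[trm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\M}[1]{\mathcal{#1}}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\Dis}{Dis}

\title{The Wulff construction for the long-range Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $d\ge2$, $s>0$, $\beta>0$ and $J_{xy}:=|x-y|^{-d-s}$. On a finite set $V\subset\Z^d$ we consider the Ising measure with plus boundary condition
$$\mu^+_V(\sigma):=\frac1{Z^+_V}\exp\Big(\beta\sum_{\{x,y\}\cap V\ne\emptyset}J_{xy}\sigma_x\sigma_y\Big),\qquad \sigma\in\{-1,1\}^{\Z^d},\ \ \sigma=1\text{ off }V.$$
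The spontaneous magnetization $m=m(\beta):=\inf_{V\ni0}\mu_V^+(\sigma_0)$ is positive above a critical value $\beta_c$. Throughout the paper $\beta>\beta_c$, so that two phases coexist. The problem of the Wulff construction is to derive from the Gibbs measure the cost and the shape of a macroscopic droplet of one phase inside the other.

For nearest-neighbour interactions this problem was solved in the plane by Dobrushin, Koteck\'y and Shlosman \cite{DKS} and, up to $\beta_c$, by Ioffe and Schonmann \cite{IS}. For $d\ge3$ it was solved by Bodineau \cite{Bo1} and by Cerf and Pisztora \cite{CP}, and the extension to all $\beta>\beta_c$ rests on \cite{Pi,Bo2,Bo3}. This theory, reviewed in \cite{BIV}, requires a finite range. For power laws, Cassandro, Merola and Picco \cite{CMP} proved phase separation when $d=1$ and the temperature is low. Cozzi, Dipierro and Valdinoci \cite{CDV} related ground states to the nonlocal minimal surfaces of \cite{CRS}. For long-range percolation, Jorritsma, Komj\'athy and Mitsche \cite{JKM} found the order of the cost of a large finite cluster in the nonlocal regime. To our knowledge, when $d\ge2$ neither the large deviation functional nor the shape of the droplet was known at positive temperature, for any $s$. We determine both, for every $s>0$ and every $\beta>\beta_c$.

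Fix a bounded Lipschitz domain $\Omega\subset\R^d$, and set $\Lambda_n:=n\Omega\cap\Z^d$, $\mu_n:=\mu^+_{\Lambda_n}$ and $u_n(x):=\sigma_{\lfloor nx\rfloor}$. We regard $u_n$ as a random point of the unit ball $X$ of $L^\infty(\Omega)$, which is compact for the distance
$$\dd(u,v):=\sup\Big\{\int_\Omega(u-v)f\,dx:\ |f|\le1,\ \operatorname{Lip}(f)\le1\Big\}.$$
A droplet $E\subset\Omega$ corresponds to the profile $u_E:=m(1-2\chi_E)$, and $P(E)$ denotes its perimeter in $\R^d$. The speed of the large deviations is
$$a_n:=n^{d-s}\ \text{ if }s<1,\qquad a_n:=n^{d-1}\log n\ \text{ if }s=1,\qquad a_n:=n^{d-1}\ \text{ if }s>1.$$

Our first result says that, at this speed, only the two pure phases are seen.

\begin{trm}[Coercivity]\label{trm1}
For every $M>0$ there is $C_M$ with the following property. If $\delta>0$ and $n$ is large, then with $\mu_n$-probability at least $1-e^{-Ma_n}$ there is $E\subset\Omega$ such that $\dd(u_n,u_E)\le\delta$ and $P(E)\le C_Ma_nn^{1-d}$.
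\end{trm}

For $s<1$ the rate function involves the two parts of the fractional perimeter,
$$\M J^1_s(E):=\int_E\int_{\Omega\setminus E}\frac{dx\,dy}{|x-y|^{d+s}},\qquad \M J^2_s(E):=\int_E\int_{\Omega^c}\frac{dx\,dy}{|x-y|^{d+s}}.$$
For $s>1$ it involves the surface tension. For each unit vector $\nu$ fix a unit cube $Q_\nu$, centred at $0$, with two faces orthogonal to $\nu$, in such a way that $Q_{-\nu}=-Q_\nu$. If $V=x+LQ_\nu$, let $H_V:=\{y:(y-x)\cdot\nu\le0\}$, and let $Z_V^\pm$ be the partition function with boundary condition $-1$ on $H_V$ and $+1$ elsewhere. Then
\begin{equation}\label{tau}
\tau(\nu):=\liminf_{L\to\infty}\ \sup_{x\in\R^d}\frac1{L^{d-1}}\log\frac{Z_V^+}{Z_V^\pm}.
\end{equation}
Let $\omega_{d-1}$ be the volume of the unit ball of $\R^{d-1}$.

\begin{trm}[Large deviations]\label{trm2}
Under $\mu_n$ the profiles $u_n$ satisfy a large deviation principle in $X$ with speed $a_n$ and rate function
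$$I(u_E)=\begin{cases}
2\beta\big(m^2\M J^1_s(E)+m\,\M J^2_s(E)\big)&\text{if }s<1,\\[2pt]
2\beta m^2\omega_{d-1}P(E)&\text{if }s=1,\\[2pt]
\int_{\partial^*E}\tau(\nu_E)\,d\M H^{d-1}&\text{if }s>1.
\end{cases}$$
Here $I=+\infty$ on all other profiles and, for $s\ge1$, on sets of infinite perimeter. For $s>1$ the one-homogeneous extension of $\tau$ is a norm.
\end{trm}

Since $X$ is compact, the large deviation principle amounts to $I^-\ge I\ge I^+$, where
$$I^-(u):=\sup_{\delta>0}\liminf_{n\to\infty}\frac{-\log\mu_n(\dd(u_n,u)<\delta)}{a_n}$$
and $I^+$ is defined in the same way with $\limsup$. Both functions are lower semicontinuous. We call these two bounds the $\Gamma$-liminf and the $\Gamma$-limsup inequality.

Notice that for $s\le1$ the rate is explicit in terms of $m$, and that the lattice leaves no anisotropy in it.

\begin{trm}[Shape of the droplet]\label{trm3}
Let $0<v<|\Omega|$. Let $W$ be the ball of volume $v$ centred at $0$ if $s\le1$, and the Wulff shape of $\tau$ of volume $v$ if $s>1$. If $s<1$, assume that $\Omega$ is a ball centred at $0$. If $s\ge1$, assume that $\Omega$ contains a translate of $\overline W$. Then the event $\int_\Omega u_n\le m(|\Omega|-2v)$ has probability $e^{-(I_*+o(1))a_n}$. Conditionally on it, the distance of $u_n$ from $\{u_E:E\in\M W\}$ tends to $0$ in probability. Here $\M W=\{W\}$ if $s<1$, $\M W$ is the set of translates of $W$ contained in $\Omega$ if $s\ge1$, and $I_*=I(u_E)$ for $E\in\M W$.
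\end{trm}

We follow the scheme by which Ambrosio, De Philippis and Martinazzi \cite{ADM} proved that $(1-s)(\M J_s^1+\M J^2_s)$ $\Gamma$-converges to $\omega_{d-1}$ times the perimeter as $s\uparrow1$. At $s=1$ their constant reappears, with $\log n$ in the role of $1/(1-s)$. For $s>1$ we use their main device. A blow-up gives a lower bound with a cell constant $\Gamma$, in which the interface is only required to be close to a hyperplane in measure. Polyhedra give an upper bound with a second constant, in which the interface is prescribed at the boundary of the cell. A gluing argument shows that the two constants agree.

In our setting the gluing must also change the boundary condition of the measure, and for this we adapt a decoupling idea of \cite{CP}. We need the gluing a second time, because the coarse graining of \cite{Pi} is not available for infinite range. We build a substitute by merging clusters scale by scale. This takes up ideas of Berger \cite{Be} and Biskup \cite{Bi} for slow decay, and of Benjamini and Tassion \cite{BT} and Severo \cite{Se} for fast decay.

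\medskip
The following conventions are used below.

\noindent -- When sites are concerned, a subset of $\R^d$ is identified with its lattice points. An edge is any pair of sites, $J(F):=\sum_{e\in F}J_e$, and $J(A,A'):=\sum_{x\in A,\,y\in A'}J_{xy}$.

\noindent -- $\phi^0_V$ and $\phi^1_V$ are the free and wired random-cluster measures, and $\xi$ is an edge configuration. Their properties (R1)--(R4) are listed in the appendix. $\PP$ is the joint law of spins and edges in $\Lambda_n$.

\noindent -- If $s>1$ and $V$ is a cube of side $L$, the edges longer than $R$ that leave $V$, or that meet $V$ and cross a given hyperplane, have total weight at most $CR^{1-s}L^{d-1}$. Indeed, at most $C|z|L^{d-1}$ of them have displacement $z$.

\section{Proof of Theorem \ref{trm1}}\label{sec2}

The main step is Proposition \ref{giant}, which finds a cluster of density almost $m$ in every large cube. We begin with the opposite bound.

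\begin{lemma}\label{large}
For every $\ve>0$ there are $R,c>0$ with the following property. Let $V$ be a large cube, or $V=\Lambda_n$ with $n$ large. With $\phi^1_V$-probability at least $1-e^{-c|V|}$, at most $(m+\ve)|V|$ sites of $V$ lie in clusters of diameter greater than $R$.
\end{lemma}

\begin{proof}
Choose $\rho$ with $\mu^+_{B_\rho}(\sigma_0)<m+\ve/2$, and let $R:=2\rho$ and $K>8\rho$ be an integer. If $B_\rho(x)\subset V$, let $Y_x$ be the indicator of the event that $x$ is joined to $B_\rho(x)^c$ by open edges of length at most $K/4$. The other variables $Y_{x'}$ with $x'\in x+K\Z^d$ depend on edges disjoint from $B_\rho(x)$. Given their values, $Y_x=1$ has probability at most $m+\ve/2$, by (R1) and (R2). Hoeffding's inequality in each residue class gives $\sum_xY_x\le(m+3\ve/4)|V|$, up to an exponentially small probability.

Any other site in a cluster of diameter greater than $R$ is within distance $\rho$ of $V^c$, or of an endpoint of an open edge longer than $K/4$ that meets $V$. The number of these edges is dominated by a sum of independent Bernoulli variables of total mean at most $CK^{-s}|V|$. For large $K$, Chernoff's bound concludes the proof.
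\end{proof}

For $V=x+LQ_\nu$, let $\Sep_\ve(V)$ be the event that there is $S\subset V$, with $|S\Delta(H_V\cap V)|\le\ve L^d$, such that no open edge joins $S$ to $V\setminus S$. This event is decreasing. For $s>1$ we set
\begin{equation}\label{Gamma}
\Gamma_\ve(\nu):=\liminf_{L\to\infty}\ \inf_{x\in\R^d}\frac{-\log\phi^0_V(\Sep_\ve(V))}{L^{d-1}},\qquad\Gamma(\nu):=\sup_{\ve>0}\Gamma_\ve(\nu).
\end{equation}
Closing all the edges that cross $\partial H_V$ shows that $\Gamma$ and $\tau$ are bounded. We shall use that $\Gamma>0$ at every inverse temperature above $\beta_c$. This is Proposition \ref{positive}, whose proof does not depend on the present section.

A \emph{sprinkling of strength $t\le1$} opens the edges independently, with probabilities $\tanh(tJ_e)$. It fails to join two disjoint sets $A,A'$ with probability at most $e^{-ctJ(A,A')}$.

\begin{lemma}[Merging]\label{merge}
There is $\gamma=\gamma(d,s)>0$ such that the following holds for every $\beta'>\beta_c$ and all large $w$. Let $Q$ be a lattice cube of side $w$, and let $\xi$ be a random configuration whose restriction to $Q$ dominates $\phi^0_{Q,\beta'}$. With probability at least $1-w^{-\gamma}$, an independent sprinkling of $Q$ of strength $w^{-\gamma}$ joins all the clusters of $\xi$ that have at least $w^{d-\gamma}$ sites in $Q$.
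\end{lemma}

\begin{proof}
There are at most $w^\gamma$ such clusters, and the edges of $Q$ between any two of them have weight at least $cw^{d-s-2\gamma}$. This settles the case $s\le1$. Let $s>1$.

\emph{Step 1.} Call \emph{cell} a lattice cube $b$ of side $r:=\lceil w^\gamma\rceil$, and let $b^*$ be its $C\sqrt w$-neighbourhood. We claim that, at inverse temperature $\beta'$,
\begin{equation}\label{mark}
\phi^0_{b^*}\big(\text{no cluster with at least $w^{1/4}$ sites meets }b\big)\le e^{-cr^{d-1}}.
\end{equation}
Let $L:=\sqrt w$ and $V:=LQ_{e_d}$. Cover the sites of $V$ within distance $r/4$ of $\partial H_V$ by $C(L/r)^{d-1}$ cells. Let $\M N_b$ be the event that all clusters of $V$ meeting $b$ have fewer than $w^{1/4}$ sites. Suppose that all the $\M N_b$ occur, and that the edges longer than $r/4$ crossing $\partial H_V$ are closed. Adding to $H_V\cap V$ the clusters that meet the cells, we obtain a set that no open edge leaves. We have added at most $CrL^{d-1}w^{1/4}=o(L^d)$ sites, so $\Sep_\ve(V)$ occurs for any fixed $\ve$ and large $w$. The FKG inequality and $\Gamma(e_d)>0$ give
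$$e^{-Cr^{1-s}L^{d-1}}\prod_b\phi^0_V(\M N_b)\le e^{-cL^{d-1}}.$$
Hence $\phi^0_V(\M N_b)\le e^{-cr^{d-1}}$ for some $b$. As $V\subset b^*$, monotonicity and translation invariance prove \eqref{mark}.

\emph{Step 2.} Fix a grid of cells and let $N:=\lceil2d\log w\rceil$. Take cubes $Q=Q_{-1}\supset Q_0\supset\dots\supset Q_N$, where $Q_j$ is a union of cells $b$ with $b^*\subset Q_{j-1}$, and $|Q\setminus Q_N|\le Cw^{d-1/2}\log w$. By \eqref{mark}, up to a probability $w^de^{-cr^{d-1}}$, we can \emph{mark} in every cell $b\subset Q_0$ one site that is joined inside $b^*$ to at least $w^{1/4}$ sites.

Let $A$ be a set with at least $w^{1/4}$ sites in $Q_j$, containing at most half of the marks of $Q_j$. If $A$ contains fewer than $w^{1/4}/(2r^d)$ of these marks, then at least $w^{1/4}/2$ of its sites lie in cells whose mark is not in $A$. Otherwise, by the isoperimetric inequality in a cube, at least $cw^{1/8}r^{-d}$ of its marks lie next to such a cell. In both cases, if $\gamma$ is small,
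\begin{equation}\label{contact}
J\big(A\cap Q_j,\{\text{marks of }Q_j\}\setminus A\big)\ge cw^{1/8}r^{-2d-s}\ge w^{1/16}.
\end{equation}

The sprinkling dominates the union of $N+1$ independent rounds of strength $w^{-2\gamma}$. Let $U_j$ be the number of clusters containing a mark of $Q_j$ after $j$ rounds. By \eqref{contact}, round $j+1$ joins every cluster containing a mark of $Q_{j+1}$, with at most one exception, to another cluster containing a mark of $Q_j$. The probability of failure is at most $w^d\exp(-cw^{1/16-2\gamma})$. Thus $U_j\ge2U_{j+1}-1$, and $U_0\le w^d$ gives $U_N=1$. Finally, a cluster with $w^{d-\gamma}$ sites in $Q$ has at least $w^{1/4}$ sites in $Q_N$. If it contains no mark of $Q_N$, then by \eqref{contact} the last round joins it to one.
\end{proof}

For a lattice cube $b$, let $C_b$ be the largest cluster formed by the edges inside $b$, with ties broken by a fixed rule. If $b$ has side $\ell$, set
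$$g_\ve(\ell):=\phi^0_b\big(|C_b|<(m-\ve)\ell^d\big).$$
Let $\ve\le\ve_0:=2^{-d-2}m$. A cube $D$ of side $2\ell$ is \emph{regular} if its $2^d$ subcubes $b$ of side $\ell$ satisfy $|C_b|\ge(m-\ve)\ell^d$ and the clusters $C_b$ are connected inside $D$. Suppose that $D$ and its subcubes all have clusters of density at least $m-\ve$, but that $D$ is not regular. Then some $C_b$ is disjoint from $C_D$, and $|C_b|+|C_D|>(m+\ve)|D|$. By (R1) and Lemma \ref{large}, given the edges disjoint from $D$, the probability that $D$ is not regular is therefore at most
\begin{equation}\label{irreg}
2^dg_\ve(\ell)+g_\ve(2\ell)+e^{-c\ell^d}.
\end{equation}

\begin{prop}\label{giant}
For every $\ve>0$ there is $c>0$ such that $g_\ve(\ell)\le e^{-c\ell^{d-1}}$ for all large $\ell$.
\end{prop}

\begin{proof}
\emph{Step 1.} We show that $g_\ve(2^k)\to0$. Let $\beta'\in(\beta_c,\beta)$, and let $w_0$ be a large power of $2$. In a cube $V$ of side $2^k$, start from a configuration of law $\phi^0_{V,\beta'}$. For $w=2w_0,4w_0,\dots,2^k$ in turn, add a sprinkling of strength $w^{-\gamma}$ in each dyadic cube of side $w$. By (R4), the result is dominated by $\phi^0_{V,\beta}$ if $w_0$ is large.

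After stage $w$, record in each dyadic cube of side $w$ the largest fraction of its sites that lie in a single cluster of $V$. Let $X_w$ be the average of these fractions. Lemma \ref{merge} gives $\EE X_w\ge\EE X_{w/2}-Cw^{-\gamma}$. By (R3), in infinite volume the sites of a cube of side $w_0$ that lie in the infinite cluster are connected within a finite distance. Hence $\liminf_k\EE X_{w_0}\ge m(\beta')$. Letting $w_0\to\infty$ and $\beta'\uparrow\beta$, and using the continuity of $m$, we find
$$\liminf_{k\to\infty}\phi^0_V\big(|C_V|/|V|\big)\ge m.$$
Together with Lemma \ref{large}, this shows that $|C_V|/|V|\to m$ in probability.

\emph{Step 2.} Fix a large power $w$ of $2$, and consider the cubes $wi+[0,2w)^d$, $i\in\Z^d$, contained in a cube of side $\ell$. By Step 1, \eqref{irreg} and \cite{LSS}, the indices of the regular ones dominate a site percolation with parameter as close to $1$ as we wish. By \cite{DP}, up to a probability $e^{-c\ell^{d-1}}$, a fraction $1-\ve$ of the indices form a connected set of regular cubes. Neighbouring cubes share a subcube, so all the corresponding clusters $C_b$ are connected. This gives a cluster of density at least $m-3\ve$, and $\ve$ is arbitrary.
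\end{proof}

Now fix $\ve\le\ve_0$ and $0<\kappa<\min\{s,1\}$, and partition $\R^d$ into \emph{blocks} of side $\ell:=\lfloor n^\kappa\rfloor$. A block is \emph{good} if all the cubes of side $2\ell$ that are made of blocks and contain it lie in $n\Omega$ and are regular. A block is \emph{bad} if it meets $n\Omega$ and is not good. Let $nN_n$ be the union of the bad blocks. Let $nE_n$ be the union of the good blocks $b$ such that $C_b$ has spin $-1$. A site is \emph{large} if its cluster has diameter greater than the constant $R$ of Lemma \ref{large}, and \emph{small} otherwise.

\begin{prop}\label{labels}
For every $M>0$ and all large $n$ there is an event $\M G_n$, with $\PP(\M G_n^c)\le e^{-Ma_n}$, on which
\begin{itemize}
\item[(a)] there are at most $C(\ve,M)a_n\ell^{1-d}$ bad blocks;
\item[(b)] at most $C\ve n^d$ large sites of $\Lambda_n$ lie outside the clusters $C_b$ of the good blocks;
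\item[(c)] $\dd(u_n,u_{E_n})\le C\ve$.
\end{itemize}
Moreover, (a) implies $|N_n|\le C(\ve,M)a_n\ell n^{-d}\to0$ and $P(E_n)\le C(\ve,M)a_nn^{1-d}$. It also implies that the clusters $C_b$ of the good blocks belong to $o(a_n)$ clusters of $\xi$. Only $e^{o(a_n)}$ pairs $(E_n,N_n)$ are compatible with (a).
\end{prop}

\begin{proof}
At most $C(n/\ell)^{d-1}$ blocks are bad because they are close to $n\partial\Omega$. Among any $3^dk$ irregular cubes, $k$ are disjoint. By \eqref{irreg} and Proposition \ref{giant}, the probability of finding $k$ disjoint irregular cubes is at most $(Cn^de^{-c\ell^{d-1}})^k$. This proves (a).

Adjacent good blocks have connected clusters $C_b$, and every component of good blocks is surrounded by bad blocks. The last assertions follow, because $\ell^{1-d}\log n\to0$.

Lemma \ref{large} and the bound $|C_b|\ge(m-\ve)\ell^d$ give (b). They also give $\sum_{b\text{ good}}\big||C_b|-m\ell^d\big|\le C\ve n^d$. Given $\xi$, the small clusters carry independent symmetric spins and have bounded size. Apply Hoeffding's inequality to a finite $\ve$-net of test functions. Up to a probability $e^{-cn^d}$, the small sites then contribute at most $C\ve$ to $\dd(u_n,u_{E_n})$, and (c) follows.
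\end{proof}

\begin{proof}[Proof of Theorem \ref{trm1}]
Apply Proposition \ref{labels} with $M+1$, once with $\ve_0$ and once with a small $\ve$. The two sets $E_n$ differ only on bad blocks, hence by a volume $o(1)$. The first set satisfies the perimeter bound and the second satisfies (c).
\end{proof}

\section{Proof of Theorem \ref{trm2}}

For $s\le1$ the two inequalities give the same constant directly. For $s>1$ they give $\Gamma$ and $\tau$ respectively, and Section \ref{secglue} identifies the two.

\subsection{The $\Gamma$-liminf inequality}

We first record a version of the main results of \cite{ADM} for truncated kernels; see also \cite{Po}. Set
$$\M L_\lambda(A,A'):=\int_A\int_{A'}\frac{\chi_{\{|x-y|>\lambda\}}}{|x-y|^{d+s}}\,dx\,dy,$$
and let $c(\lambda):=1$ if $s<1$ and $c(\lambda):=\log(1/\lambda)$ if $s=1$.

\begin{lemma}\label{trunc}
Let $s\le1$, $\lambda_j\to0$ and $E_j\subset\Omega$, with $\M L_{\lambda_j}(E_j,E_j^c)\le Cc(\lambda_j)$. Then a subsequence of $(E_j)$ converges in measure. If $s=1$ and $E_j\to E$, then $\omega_{d-1}P(E)\le\liminf_j\M L_{\lambda_j}(E_j,E_j^c)/c(\lambda_j)$.
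\end{lemma}

\begin{proof}
Let $\chi_j:=\chi_{E_j}$ and $D_j(h):=\|\chi_j(\cdot+h)-\chi_j\|_1$, so that
$$\M L_\lambda(E_j,E_j^c)=\frac12\int_{|h|>\lambda}D_j(h)|h|^{-d-s}\,dh.$$
Let $\rho_r$ be a mollifier supported in $\{r<|h|<2r\}$. If $s<1$, then $\|\chi_j-\chi_j*\rho_r\|_1\le Cr^s$ whenever $r>\lambda_j$, which gives compactness. If $s=1$, there is $r_j\in[\lambda_j,\sqrt{\lambda_j}]$ for which the integral over $\{r_j<|h|<2r_j\}$ is bounded. Then $\|\chi_j-\chi_j*\rho_{r_j}\|_1\le Cr_j$ and $\|\nabla(\chi_j*\rho_{r_j})\|_1\le C$, which again gives compactness.

Finally, fix $r$ and put $v_j:=\chi_j*\rho_r$. Then $D_j(h)\ge\|h\cdot\nabla v_j\|_1-C_r|h|^2$. Integrating over $\lambda_j<|h|<1$ and using $\int_{S^{d-1}}|e\cdot e_1|\,de=2\omega_{d-1}$, we get
$$\M L_{\lambda_j}(E_j,E_j^c)\ge\omega_{d-1}\|\nabla v_j\|_1\log(1/\lambda_j)-C_r.$$
Let $j\to\infty$ and then $r\to0$.
\end{proof}

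\begin{lemma}\label{inf1}
If $s\le1$, then $I^-\ge I$.
\end{lemma}

\begin{proof}
Let $I^-(u)<M$, fix a small $\ve$, and apply Proposition \ref{labels} with $M+1$ and $\kappa=\ve$. For infinitely many $n$ there is a deterministic pair $(E,N)$, compatible with (a), such that
\begin{equation}\label{pair}
\dd(u_E,u)\le C\ve,\qquad\PP\big((E_n,N_n)=(E,N)\big)\ge e^{-(M+o(1))a_n}.
\end{equation}

Condition on the edges inside each of the blocks that this pair declares good. We may assume that $|C_b|\ge(m-\ve)\ell^d$ for all these blocks. Let $A^-$ be the union of the $C_b$ with $b\subset nE$. Let $A^+$ be the union of the remaining ones and of $\Lambda_n^c$. The conditional law of $\sigma$ is a ferromagnetic Ising measure, in which each revealed cluster is contracted to a point and all unrevealed edges keep their couplings.

Let $Y^\pm$ be its total weight on the event that $\sigma=1$ on $A^+$ and $\sigma=\pm1$ on $A^-$. The edges between $A^-$ and $A^+$ contribute the factor $e^{-2\beta J(A^-,A^+)}$ to $Y^-/Y^+$. The rest is a ratio of two partition functions for the other spins, and it is at most $1$. Indeed, expand each $e^{K\sigma\sigma'}$ as $\cosh K+\sigma\sigma'\sinh K$. The two expansions have the same terms up to sign, and those of $Y^+$ are nonnegative. The conditional probability of the event in \eqref{pair} is thus at most $e^{-2\beta J(A^-,A^+)}$.

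Take $\lambda:=\ve$ if $s<1$, and $\lambda:=n^{2\ve-1}$ if $s=1$. Since $\lambda n\gg\ell$, the kernel is constant up to a factor $1+o(1)$ on pairs of blocks at distance at least $\lambda n/2$. Hence
$$\frac{J(A^-,A^+)}{n^{d-s}}\ge(1-o(1))\big[(m-\ve)^2\M L_\lambda(E,\Omega\setminus E)+(m-\ve)\M L_\lambda(E,\Omega^c)\big]-C|N|\lambda^{-s}.$$
In both cases $|N|\lambda^{-s}\to0$. Letting $\ve\to0$ along a diagonal sequence, we find $\lambda_j\to0$ and sets $E_j$ with $u_{E_j}\to u$ in $X$ and
$$\limsup_{j\to\infty}\frac{2\beta}{c(\lambda_j)}\big[m^2\M L_{\lambda_j}(E_j,\Omega\setminus E_j)+m\M L_{\lambda_j}(E_j,\Omega^c)\big]\le M.$$
By Lemma \ref{trunc}, $u=u_E$ for some $E$, and $E_j\to E$ in measure. If $s<1$, Fatou's lemma gives $I(u)\le M$. If $s=1$, the same follows from Lemma \ref{trunc} and $m\ge m^2$.
\end{proof}

For $s>1$ we use the blow-up method of \cite{FM2}, as in \cite{ADM}.

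\begin{lemma}\label{inf2}
Let $s>1$ and $I^-(u)<\infty$. Then $u=u_E$ with $P(E)<\infty$. If $\Gamma(\nu_E)$ is measurable, then $I^-(u)\ge\int_{\partial^*E}\Gamma(\nu_E)\,d\M H^{d-1}$.
\end{lemma}

\begin{proof}
The first assertion follows from Theorem \ref{trm1} and compactness in $BV$. Fix $\eta>0$. For each $\nu$ choose $\ve(\nu)>0$ with $\Gamma_{\ve(\nu)}(\nu)\ge\Gamma(\nu)-\eta$. We apply De Giorgi's structure theorem and the Vitali--Morse covering theorem \cite{AFP} at the Lebesgue points of $\Gamma(\nu_E)$. We obtain finitely many disjoint cubes $K_j=x_j+r_jQ_{\nu_j}$ such that, with $\ve_j:=\ve(\nu_j)$,
$$|(E\Delta H_{K_j})\cap K_j|<\tfrac12\ve_jr_j^d,\qquad\sum_jr_j^{d-1}\Gamma_{\ve_j}(\nu_j)\ge\int_{\partial^*E}\Gamma(\nu_E)\,d\M H^{d-1}-C\eta.$$
These cubes may cross $\partial\Omega$.

Apply Proposition \ref{labels} with $M$ large and $\ve$ small, and suppose that $\M G_n$ occurs and $\dd(u_n,u)<\ve$. Then $\dd(u_{E_n},u_E)\le C\ve$. Weak convergence of characteristic functions to a characteristic function is strong, so $|E_n\Delta E|$ is as small as we wish.

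Let $S_j$ consist of the large sites of $nK_j$ with spin $-1$, and of the small sites of $nK_j$ whose cluster meets $nH_{K_j}$. No open edge joins $S_j$ to $nK_j\setminus S_j$. By (b), the set $S_j$ differs from $nH_{K_j}\cap nK_j$ in at most
$$n^d\big(|(E\Delta H_{K_j})\cap K_j|+|E_n\Delta E|+C\ve+o(1)\big)$$
sites. So $\Sep_{\ve_j}(nK_j)$ occurs for every $j$. These events are decreasing, and (R1) yields
$$\mu_n(\dd(u_n,u)<\ve)\le e^{-Ma_n}+\prod_j\phi^0_{nK_j}\big(\Sep_{\ve_j}(nK_j)\big).$$
We conclude by \eqref{Gamma}, letting $M\to\infty$ and $\eta\to0$.
\end{proof}

\subsection{The $\Gamma$-limsup inequality}

Since $I^+$ is lower semicontinuous, it is enough to consider a class of sets that is dense in energy. We take the polyhedra $\Pi\Subset\Omega$. To see that they are dense, first push $E$ into a compact subset of $\Omega$ with the flow of a smooth inward vector field. If $s\ge1$, then use the usual approximation with convergence of the perimeter. For $s>1$ this needs Reshetnyak's theorem and the continuity of $\tau$, which is proved in Section \ref{secglue}. If $s<1$, write
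\begin{equation}\label{split}
I(u_E)=2\beta m^2\M L_0(E,E^c)+2\beta(m-m^2)\M J_s^2(E).
\end{equation}
The last term is continuous for convergence in measure. For the first term, mollify $\chi_E$ and select a smooth superlevel set by the fractional coarea formula (see \cite{ADM}). Then approximate this set in measure by polyhedra of bounded perimeter, which implies convergence in $W^{s,1}$.

\begin{lemma}\label{sup}
For every polyhedron $\Pi\Subset\Omega$ and every $s>0$ we have $I^+(u_\Pi)\le I(u_\Pi)$.
\end{lemma}

\begin{proof}
Let $A:=n\Pi\cap\Z^d$ and $\delta>0$.

\emph{Case 1: $s\le1$.} Let $x,y$ be at distance more than $R$ from $\Lambda_n^c$. By Griffiths' inequality,
$$m\le\mu_n(\sigma_x)\le\mu^+_{B_R}(\sigma_0),\qquad\mu_n(\sigma_x\sigma_y)\le\mu^+_{B_R(x)\cup B_R(y)}(\sigma_x\sigma_y).$$
The last quantity tends to $\mu^+_{B_R}(\sigma_0)^2$ as $|x-y|\to\infty$, and this tends to $m^2$ as $R\to\infty$. In particular $u_n\to m$ in $X$, in probability. Let $\M U$ be the event that $\dd(u_n,u_\Pi)<\delta$ holds after the spins of $A$ are reversed. Then $\mu_n(\M U)\to1$, and Jensen's inequality gives
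\begin{align*}
\mu_n(\dd(u_n,u_\Pi)<\delta)&=\mu_n\Big(\chi_{\M U}\exp\Big(-2\beta\sum_{x\in A,\,y\notin A}J_{xy}\sigma_x\sigma_y\Big)\Big)\\
&\ge\mu_n(\M U)\exp\Big(-2\beta\sum_{x\in A,\,y\notin A}J_{xy}\,\mu_n(\sigma_x\sigma_y\mid\M U)\Big).
\end{align*}
The number of $x\in A$ with $x+z\notin A$ is $n^d|\Pi\setminus(\Pi-z/n)|+O(n^{d-1})$. Hence $J(A,A^c)=O(a_n)$, and the pairs at bounded distance contribute $O(n^{d-1})=o(a_n)$. So do the pairs with $y\in\Lambda_n$ at bounded distance from $\Lambda_n^c$. The last sum is therefore at most
$$m^2J(A,\Lambda_n\setminus A)+mJ(A,\Lambda_n^c)+o(a_n).$$
If $s<1$, the Riemann sums converge after division by $a_n$, and we are done. If $s=1$, then $J(A,\Lambda_n^c)=O(n^{d-1})$. Moreover, $|\Pi\setminus(\Pi-h)|\le\int_{\partial\Pi}(h\cdot\nu)_+$ and $\sum_{0<|z|\le n}(z\cdot\nu)_+|z|^{-d-1}\sim\omega_{d-1}\log n$. Thus $J(A,A^c)\le(\omega_{d-1}P(\Pi)+o(1))a_n$.

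\emph{Case 2: $s>1$.} For a cube $V=x+LQ_\nu$, let $\Dis(V)$ be the decreasing event that there is $S\subset\Z^d$, equal to $H_V$ outside $V$, such that no open edge meeting $V$ joins $S$ to $S^c$. By (R2),
\begin{equation}\label{dis}
\phi^1_V(\Dis(V))=Z_V^\pm/Z_V^+.
\end{equation}
Fix $\eta>0$ and large numbers $R\ll L_0$. For each face of $\Pi$, with outer normal $\nu$, choose $L\ge L_0$ such that \eqref{dis} is at least $e^{-(\tau(\nu)+\eta)L^{d-1}}$ for all translates of $LQ_\nu$. Tile the corresponding face of $n\Pi$ with such cubes $V_j$, centred on it, leaving out a strip of width about $\eta n$ along its boundary. For large $n$ all these cubes are disjoint, and $A=H_{V_j}$ within distance $c_\eta n$ of $V_j$.

Let $F$ consist of the edges from $A$ to $A^c$ that are not contained in a single cube, and of the edges longer than $c_\eta n$ that meet a cube. Separating the edges shorter and longer than $R$, we find
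$$J(F)\le C\big(\eta+R/L_0+R^{1-s}+o(1)\big)n^{d-1}.$$
Let $\M D$ be the event that $F$ is closed and that every $\Dis(V_j)$ occurs. By (R1), for suitable $R$ and $L_0$,
$$\PP(\M D)\ge\exp\big(-(I(u_\Pi)+C\eta)n^{d-1}\big).$$

On $\M D$, let $S$ agree in each $V_j$ with the set given by $\Dis(V_j)$, and with $A$ elsewhere. We claim that no open edge $\{x,y\}$ leaves $S$. This is clear if the edge lies in one cube. Otherwise $\chi_A(x)=\chi_A(y)$. If $x\in V_j$, then $\chi_S(x)=\chi_{H_{V_j}}(y)=\chi_A(y)$. If $x$ is in no cube, then $\chi_S(x)=\chi_A(x)$. The same holds for $y$, and the claim follows.

So $S\subset\Lambda_n$ is a union of clusters, and it differs from $A$ only at bounded distance from $n\partial\Pi$. Apply Proposition \ref{labels} with $M$ large and $\ve$ small. Given $\xi\in\M D$ satisfying (a), the clusters $C_b$ of the good blocks belong to $o(a_n)$ clusters. With conditional probability $e^{-o(a_n)}$, those contained in $S$ have spin $-1$ and the others have spin $1$. In that case $|E_n\Delta\Pi|\to0$, and (c) gives $\dd(u_n,u_\Pi)<\delta$ on $\M G_n$. Hence
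$$\mu_n(\dd(u_n,u_\Pi)<\delta)\ge(\PP(\M D)-e^{-Ma_n})e^{-o(a_n)}-e^{-Ma_n},$$
and we let $\eta\to0$.
\end{proof}

This proves Theorem \ref{trm2} for $s\le1$.

\subsection{Gluing and identification of the surface tension}\label{secglue}

From now on $s>1$. The next lemma adapts an idea of \cite{CP}. It uses no coarse graining, which is what allows us to apply its consequences in Section \ref{sec2}.

\begin{lemma}[Decoupling]\label{dec}
Fix $\delta\in(0,1)$. Let $V$ be a cube of side $L$. Let $\M D$ be a decreasing event that depends only on the edges inside the concentric cube of side $(1-\delta)L$. Then $\phi^1_V(\M D)\ge e^{-o(L^{d-1})}\phi^0_V(\M D)$ as $L\to\infty$, uniformly in $V$ and $\M D$.
\end{lemma}

\begin{proof}
Let $U$ be the concentric cube of side $(1-\delta/2)L$, and call \emph{outer} the edges not contained in $U$. By the FKG inequality we can couple $\xi^0\sim\phi_V^0(\cdot\mid\M D)$ and $\xi^1\sim\phi^1_V$ so that $\xi^0\le\xi^1$. The open outer edges of $\xi^i$ induce a partition $\pi^i$ of $U$, and $\pi^0$ is finer than $\pi^1$. Let $\Delta$ be the difference between their numbers of classes.

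Write $\psi^\pi$ for the random-cluster measure in $U$ with wiring $\pi$. The cluster counts for the two wirings differ by an amount between $0$ and $\Delta$. Hence $\psi^{\pi^1}(\M D)\ge2^{-\Delta}\psi^{\pi^0}(\M D)$. By Bayes' formula, $\psi^{\pi^0}(\M D)<\frac14\phi_V^0(\M D)$ has probability at most $\frac14$. By Markov's inequality, so does $\Delta>4\EE\Delta$. Therefore
$$\phi^1_V(\M D)=\EE\,\psi^{\pi^1}(\M D)\ge\tfrac18\,2^{-4\EE\Delta}\phi^0_V(\M D),$$
and it remains to show that $\EE\Delta=o(L^{d-1})$.

If $x$ is at bounded distance from $\partial U$, then $\M D$ does not depend on the edges meeting $B:=B_{\delta L/8}(x)$. On those edges, the laws of both $\xi^0$ and $\xi^1$ lie between $\phi^0_B$ and $\phi^1_B$. By (R3), near $x$ both laws converge to $\phi$ as $L\to\infty$, and the probability that $\xi^0$ and $\xi^1$ disagree on a given edge tends to $0$. This probability is also at most $2\beta J_e$.

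Fix $1\ll R\ll\rho$, and let $U'$ be the cube obtained by moving the faces of $U$ outwards by $\rho$. Consider the clusters formed by the outer edges of $\xi^0$ that meet $U$. The number $\Delta$ is at most the number of those that are not outer clusters of $\xi^1$. Such a cluster is of one of three types.

\emph{(i) It is contained in $U'$.} Then it meets an outer edge on which $\xi^0\ne\xi^1$. At most $C(\rho+|z|)L^{d-1}$ outer edges with displacement $z$ meet $U'$. By dominated convergence in $z$, the expected number of these clusters is $o(L^{d-1})$.

\emph{(ii) It leaves $U'$ by an edge longer than $R$.} The expected number of these clusters is at most $CR^{1-s}L^{d-1}$.

\emph{(iii) It contains a site within distance $R$ of $\partial U'$.} Cover these sites by $C(L/R)^{d-1}$ lattice cubes $b$ of side $R$. The $\rho/2$-neighbourhood $b^+$ of $b$ is disjoint from $U$. Call $b$ \emph{ambiguous} if two of its sites are connected to the complement of $b^+$, but not to each other inside $b^+$. A cube that is not ambiguous meets at most one of our clusters, and any cube meets at most $R^d$.

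Altogether,
$$\limsup_{L\to\infty}L^{1-d}\EE\Delta\le C\big(R^{1-s}+R^{1-d}+R\,\phi(b\text{ is ambiguous})\big).$$
The last term tends to $0$ as $\rho\to\infty$, because the infinite cluster is unique. Then let $R\to\infty$.
\end{proof}

\begin{prop}[Gluing]\label{glue}
For every $\eta>0$ there is $\ve>0$ such that, for all large $L$ and all cubes $V=x+LQ_\nu$,
$$\phi^1_V(\Dis(V))\ge e^{-\eta L^{d-1}}\phi^0_V(\Sep_\ve(V)).$$
\end{prop}

\begin{proof}
Let $V_t$ be the concentric cube of side $t$, and write $H:=H_V$. We choose in this order $\delta$ small, $R$ large and $\ve$ small. The region $V_{(1-\delta)L}\setminus V_{(1-2\delta)L}$ contains at least $c\delta L/R$ disjoint shells $T=V_{t+2R}\setminus V_t$, each with at most $CRL^{d-1}$ sites. If $S$ realizes $\Sep_\ve(V)$, then for one of these shells the set $Y:=(S\Delta H)\cap T$ has at most $C\ve RL^{d-1}/\delta$ sites. For small $\ve$ there are at most $e^{\eta L^{d-1}/3}$ possible pairs $(t,Y)$.

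For a given pair, let $\M D$ be the event that some $S\subset V_{t+2R}$, with $(S\Delta H)\cap T=Y$, is joined to $V_{t+2R}\setminus S$ by no open edge. For at least one pair,
$$\phi^0_V(\M D)\ge e^{-\eta L^{d-1}/3}\phi^0_V(\Sep_\ve(V)).$$
The event $\M D$ is decreasing, and Lemma \ref{dec} gives $\phi^1_V(\M D)\ge e^{-\eta L^{d-1}/3}\phi^0_V(\M D)$.

Let $F$ consist of the edges that meet $Y$, the edges longer than $R$ that leave $V_t$, and the edges that meet $V\setminus V_t$ and cross $\partial H$. Then
$$2\beta J(F)\le C\big(\ve R/\delta+R^{1-s}+\delta\big)L^{d-1}\le\eta L^{d-1}/3.$$
Suppose that $\M D$ occurs and that $F$ is closed, and put $S':=(S\cap V_t)\cup(H\setminus V_t)$. An open edge inside $V_t$ does not leave $S'$. Neither does an open edge that meets $V$ and is disjoint from $V_t$. An open edge from $x\in V_t$ to $y\notin V_t$ has $y\in T\setminus Y$, so that $\chi_{S'}(y)=\chi_S(y)=\chi_{S'}(x)$. Thus $\Dis(V)$ occurs, and the FKG inequality concludes the proof.
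\end{proof}

\begin{prop}\label{positive}
For every $\beta>\beta_c$ and every $\nu$ we have $\Gamma(\nu)\ge\tau(\nu)>0$.
\end{prop}

\begin{proof}
Let $V$ be a translate of $LQ_\nu$ and $V'$ a translate of $(L-2\sqrt d)Q_\nu$. After a lattice translation, $V'\subset V$ and the two centres are at distance at most $\sqrt d$. Then, for large $L$,
$$\phi^0_V(\Sep_{\ve/2}(V))\le\phi^0_{V'}(\Sep_\ve(V')).$$
So the value of $\Gamma$ does not change if $\inf_x$ is replaced by $\sup_x$ in \eqref{Gamma}. Proposition \ref{glue} and \eqref{dis} now give $\tau\le\Gamma$.

For the positivity we repeat the argument of Lebowitz and Pfister \cite{LP}. Denote by $\langle\cdot\rangle^+$ and $\langle\cdot\rangle^\pm$ the averages in $V$ with the two boundary conditions, and put $r_x:=\langle\sigma_x\rangle^\pm/\langle\sigma_x\rangle^+$. Lebowitz's inequality \cite{Le} states that
$$\langle\sigma_x\sigma_y\rangle^+-\langle\sigma_x\sigma_y\rangle^\pm\ge\big|\langle\sigma_x\rangle^+\langle\sigma_y\rangle^\pm-\langle\sigma_x\rangle^\pm\langle\sigma_y\rangle^+\big|,$$
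and it also holds when $y\notin V$. The right-hand side is at least $m^2|r_x-r_y|$. At least $cL^{d-1}$ lattice lines, in a suitable coordinate direction, cross $\partial H_V$ inside the concentric cube of side $L/2$. Along each of them $r_x$ passes from $-1$ to $1$ on edges that meet $V$. Hence
$$\frac{d}{d\beta}\log\frac{Z_V^+}{Z_V^\pm}\ge c\,m(\beta)^2L^{d-1}.$$
Integrating in $\beta$ gives $\tau>0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{trm2}]
For a polyhedron $\Pi\Subset\Omega$, Lemmas \ref{inf2} and \ref{sup} give
$$\int_{\partial\Pi}\Gamma(\nu)\,d\M H^{d-1}\le I^-(u_\Pi)\le I^+(u_\Pi)\le\int_{\partial\Pi}\tau(\nu)\,d\M H^{d-1}.$$
Since $\tau\le\Gamma$, equality holds throughout, and $\Gamma=\tau$. In particular $\int_{\partial\Pi}\tau(\nu)$ is lower semicontinuous on polyhedra. Extend $\tau$ one-homogeneously, and approximate a face with normal $\nu_1+\nu_2$ by fine staircases with normals $\nu_1$ and $\nu_2$. We obtain $\tau(\nu_1+\nu_2)\le\tau(\nu_1)+\tau(\nu_2)$. As $\tau$ is even and positive, it is a norm, and so it is continuous. Lemma \ref{inf2} now gives $I^-\ge I$. Lemma \ref{sup} and the density of polyhedra give $I^+\le I$.
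\end{proof}

\section{Proof of Theorem \ref{trm3}}

We first check that the minimizers of $I(u_E)$ among the sets $E\subset\Omega$ with $|E|\ge v$ are exactly the elements of $\M W$. For $s\ge1$ this is the isoperimetric inequality, or Wulff's theorem, with the case of equality \cite{FM1}.

For $s<1$ we use \eqref{split}. The set $W$ minimizes $\M L_0(E,E^c)$, by the fractional isoperimetric inequality \cite{FS}. The function $x\mapsto\int_{\Omega^c}|x-y|^{-d-s}dy$ is positive, radial and strictly subharmonic in the ball $\Omega$, so it is strictly increasing in $|x|$. Hence $W$ is the only minimizer of $\M J_s^2$. Since $0<m<1$, it is the only minimizer of \eqref{split}.

The set $\M K:=\{u\in X:\int_\Omega u\le m(|\Omega|-2v)\}$ is closed. Its interior contains $u_E$ whenever $E\subset\Omega$ is a translate of $\lambda W$ with $\lambda>1$. Letting $\lambda\downarrow1$, we see that the infimum of $I$ equals $I_*$ both on $\M K$ and on its interior. By Theorem \ref{trm2}, $\mu_n(u_n\in\M K)=e^{-(I_*+o(1))a_n}$.

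The points of $\M K$ at distance at least $\delta$ from the minimizers form a compact set, on which $\min I>I_*$. By Theorem \ref{trm2} again, its conditional probability tends to $0$ exponentially in $a_n$. \hfill$\square$

\section{Appendix. Facts on the random-cluster model}

Let $p_e:=1-e^{-2\beta J_e}$. The random-cluster weight of a configuration is
$$2^{\#\text{clusters}}\prod_ep_e^{\xi_e}(1-p_e)^{1-\xi_e}.$$
The free measure $\phi^0_V$ uses the edges inside $V$, all others being closed. The wired measure $\phi^1_V$ uses the edges that meet $V$, all others being open. The facts (R1) and (R2) are classical; see \cite{ACCN,Gr}.

\begin{itemize}
\item[(R1)] Both measures satisfy the FKG inequality. Let $F$ be a set of edges, all inside $V$ in the free case. Given the other edges, the law on $F$ dominates the free measure on $F$. If $U\subset V$, then given the edges disjoint from $U$, the law of the edges meeting $U$ is dominated by $\phi^1_U$. In particular, the open edges of the model are dominated by independent ones with probabilities $p_e\le2\beta J_e$, and a set $F$ of them is closed with probability at least $e^{-2\beta J(F)}$.

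\item[(R2)] (Edwards--Sokal coupling.) Sample $\xi$ from $\phi^1_V$. Give spin $1$ to the cluster of $V^c$, and independent symmetric spins to the other clusters. The resulting spins have law $\mu_V^+$. For any boundary condition, the ratio of its partition function to $Z_V^+$ is the $\phi^1_V$-probability that no path of open edges meeting $V$ joins two opposite boundary spins.

\item[(R3)] As $V\uparrow\Z^d$, the measures $\phi^0_V$ and $\phi^1_V$ converge to the same limit $\phi$, and $m$ is continuous on $(\beta_c,\infty)$. These are theorems of Raoufi \cite{Ra}, valid for summable, invariant and irreducible ferromagnetic couplings. Under $\phi$ the origin lies in an infinite cluster with probability $m$, and there is at most one infinite cluster \cite{GKN}.

\item[(R4)] The union of a configuration of law $\phi^0_{V,\beta'}$ and of independent sprinklings of strengths $t_k$ is dominated by $\phi^0_{V,\beta'+\sum t_k}$. Indeed, split each edge into parallel edges with parameters $\beta',t_1,t_2,\dots$, and apply (R1) on the resulting multigraph. The free measure on a single edge with parameter $t$ opens it with probability $\tanh(tJ_e)$.
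\end{itemize}

In Proposition \ref{giant} we used two further results. By \cite{LSS}, a $\{0,1\}$-valued field on a subset of $\Z^d$ in which each variable equals $1$ with conditional probability at least $p$, given the variables beyond a fixed distance, dominates a product measure whose density tends to $1$ as $p\to1$. By \cite{DP}, for every $\ve>0$, site percolation with parameter close enough to $1$ in a cube of side $k$ has a cluster with at least $(1-\ve)k^d$ sites, with probability at least $1-e^{-ck^{d-1}}$ for large $k$.

\end{document}
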